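\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fl}{\mathcal{F}\!\ell}
\newcommand{\an}{\mathrm{an}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Homotopy types of $p$-adic Shimura varieties]{Homotopy types of $p$-adic Shimura varieties \\ with parahoric level}
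\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of the Berkovich space of a compact Shimura variety with parahoric level at $p$, and that of the good reduction locus in the non-compact case. At Iwahori level each connected component is an iterated suspension of an arithmetic quotient of a Bruhat--Tits building. At larger parahoric levels the components are contractible. The theorem rests on standard properties of integral models, which are known for Hodge type data with simply connected derived group at odd unramified primes. The proof is uniform in the group. Its main step lifts the centrality of the admissible locus in the mod $p$ Iwahori--Hecke algebra to a homotopy equivalence between tubes in the local model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be the reductive group of a Shimura datum of dimension $d>0$, and let $p$ be a prime. When the level at $p$ is parahoric, the special fiber of the Shimura variety looks locally like a union of Schubert varieties in an affine flag variety. Cass and Xu \cite{CX} showed that Schubert varieties, and the fibers of their convolution maps, have the mod $p$ \'etale cohomology of a point. They deduced explicit formulas in mod $p$ Hecke algebras.

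In this paper we show that the same Hecke algebras control the homotopy type of the Berkovich space of the Shimura variety over $\mathbb{C}_p$. This homotopy type is classical for modular curves and for varieties uniformized by Drinfeld's space (see \S\ref{sect-background}). We prove that at Iwahori level the answer in the uniformized case holds in general, up to suspension.

\subsection{Main results}
We assume that $G^{\der}$ is simply connected, that $G^{\ad}$ is $\Q$-simple, and that $G$ splits over an unramified extension of $\Q_p$. Let $\mu$ be the Hodge cocharacter. Let $K=K_pK^p$ be a neat level with $K_p$ parahoric. If $\mu$ is trivial on a $\Q_p$-simple factor of $G^{\ad}$, we take $K_p$ to be Iwahori in that factor.

Let $\mathcal{S}$ be an integral model of level $K$, and let $\mathcal{S}_\eta$ be the generic fiber of its $p$-adic completion, viewed as a Berkovich space over $\mathbb{C}_p$. If $\mathcal{S}$ is proper, then $\mathcal{S}_\eta$ is the analytification of the Shimura variety. In general it is the locus of good reduction. We use four properties (S1)--(S4) of integral models, which are stated in \S\ref{sect-models}. By \cite{KP, KPZ, Zhou, vH} they hold if the datum is of Hodge type, $p>2$, and $G_{\Q_p}$ is unramified.

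\subsubsection{Shimura varieties}
Let $H$ be the inner form of $G$ which uniformizes the basic locus. Thus $H(\mathbb{R})$ is compact modulo its center, $H(\A_f^p)=G(\A_f^p)$, and $H_{\Q_p}$ is the $\sigma$-centralizer $J$ of a basic element. Let $\mathscr{B}$ be the building of the product of those factors of $J^{\ad}$ on which $\mu$ is non-trivial, and let $r=\dim\mathscr{B}$. To each connected component $X$ of $\mathcal{S}_\eta$ we attach a finite complex $B$ of dimension $r$, whose cells are adelic double cosets for $H$ (\S\ref{sect-B}). If $r>0$ it is the quotient of $\mathscr{B}$ by a $p$-arithmetic subgroup of $H(\Q)$. If $r=0$ it is a finite set.

\begin{theorem}[Theorem \ref{thm-main}]\label{intro-main}
Assume \textup{(S1)--(S4)}, and let $X$ be a connected component of $\mathcal{S}_\eta$.
\begin{enumerate}
\item If $K_p$ is an Iwahori subgroup, then $X$ is homotopy equivalent to the $(d-r)$-fold suspension $\Sigma^{d-r}B$.
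\item If $K_p$ is not an Iwahori subgroup, then $X$ is contractible.
\end{enumerate}
\end{theorem}

For example, take a unitary similitude group over $\Q$ of signature $(a,b)$ at a split prime. Then $d=ab$ and $r=\gcd(a,b)-1$, so $X$ is a wedge of $d$-spheres at Iwahori level when $\gcd(a,b)\le 2$.

On homology the theorem gives a Jacquet--Langlands isomorphism with arbitrary coefficients, including $\Z$ and $\F_p$.

\begin{cor}[Corollary \ref{cor-JL}]
Let $K_p$ be an Iwahori subgroup and $\Lambda$ an abelian group. Then
$$\widetilde H_i(X,\Lambda)\cong\widetilde H_{i-d+r}(B,\Lambda)\quad\text{for all } i.$$
If $r>0$, then $H_d(X,\Lambda)$ is the group of $\Lambda$-valued Steinberg automorphic forms on $H$ supported on the chambers of $B$.
\end{cor}

For proper $\mathcal{S}$, the singular cohomology of $\mathcal{S}_\eta$ with coefficients in $\Q_\ell$, $\ell\neq p$, is the weight zero part of \'etale cohomology \cite{Ber00}. The corollary therefore computes an integral form of this part, together with its torsion.

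\subsubsection{Local models}
The proof has a local part which does not involve Shimura varieties. Let $M$ be the Iwahori local model of Pappas--Zhu \cite{PZ}. Its generic fiber is a partial flag variety, and its special fiber is the union of the Schubert cells $\Fl_w^\circ$ for $w$ in the admissible set $\Adm(\mu)$.

\begin{theorem}[Theorem \ref{thm-tubes}]\label{intro-tubes}
Let $w\in\Adm(\mu)$. The set of points of $M_\eta$ which reduce into $\bigcup_{v\ge w}\Fl^\circ_v$ is contractible.
\end{theorem}

Local models are usually far from polystable, so Berkovich's theory of skeleta \cite{Ber99} does not apply to them. Theorem \ref{intro-tubes} takes its place.

\begin{theorem}[Theorem \ref{thm-dual}]
Let $\mathcal{X}$ be a quasi-projective scheme with a local model diagram at some parahoric level. Then $\mathcal{X}_\eta$ is homotopy equivalent to the order complex of the poset of pairs $(w,Z)$, where $w\in\Adm(\mu)$ and $Z$ is a connected component of the Kottwitz--Rapoport stratum attached to $w$.
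\end{theorem}

\subsection{Background}\label{sect-background}
For modular curves, Theorem \ref{intro-main} follows from the work of Deligne--Rapoport \cite{DR}. There $B$ is the set of supersingular points, and $\Sigma B$ is the dual graph of the special fiber. For varieties uniformized by Drinfeld's space one has $d=r$, and the statement follows from \cite[Chapter 6]{RZ} and the retraction of Drinfeld's space onto the building \cite{Ber95}. For curves, the integral homology of these complexes gives the character groups in Ribet's work on level lowering \cite{Rib}. Our global input is the dichotomy for Kottwitz--Rapoport strata, which are either disjoint unions of Deligne--Lusztig varieties or irreducible in each component. It was found by G\"ortz--Yu \cite{GY} for Siegel varieties and extended in \cite{GH, vH}.

\subsubsection{Mod $p$ Hecke algebras}
Let $s$ be a simple affine reflection and let $\phi_s$ be the characteristic function of the corresponding minimal parahoric, as in \cite{CX}. For $f$ in the mod $p$ Iwahori--Hecke algebra of a split group we have
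$$(\phi_s*f)(v)=f(\min(v,sv)),\qquad (f*\phi_s)(v)=f(\min(v,vs)).$$
The characteristic function of $\Adm(\mu)$ is central. This was proved by Ollivier \cite{Oll}, and Cass \cite{Cass} derived it from Gaitsgory's construction of central sheaves \cite{Gai}. Proposition \ref{prop-central} replaces the equality of the two values above by a homotopy equivalence between two tubes. The diagram used to prove it is Gaitsgory's.

\subsubsection{Admissible sets}
We also use that $\Adm(\mu)$ with its least element removed is a homology sphere. Stronger statements are known from total positivity and shellability \cite{HeLam, Wil, HSY}. We include a short proof, since what we need follows directly from Proposition \ref{prop-central}.

\begin{remark}
These results fall short of the geometrization of the mod $p$ local Langlands correspondence which motivates \cite{CX}. We do not treat levels deeper than Iwahori, groups which are ramified at $p$, or the part of a non-compact Shimura variety which specializes to the boundary.
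\end{remark}

\section{Geometric results}
\subsection{Berkovich spaces}
\subsubsection{Notations}
Let $k=\overline{\F}_p$, $\mathcal{O}=W(k)$ and $C=\mathbb{C}_p$. For a quasi-projective $\mathcal{O}$-scheme $\mathcal{X}$, let $\mathcal{X}_\eta\subset(\mathcal{X}_C)^{\an}$ be the set of points $x$ which extend to the valuation ring $\mathscr{H}(x)^\circ$ of their completed residue field. We use the same notation for schemes over $\mathscr{H}(x)^\circ$. There is a reduction map $\mathcal{X}_\eta\to\mathcal{X}_k$, and the preimage of a subset of $\mathcal{X}_k$ is called its \emph{tube}. If $f\colon\mathcal{X}\to\mathcal{Y}$ is a morphism and $y\in\mathcal{Y}_\eta$, then
\begin{equation}\label{eqn-fiber}
f_\eta^{-1}(y)=(\mathcal{X}\times_{\mathcal{Y}}\mathscr{H}(y)^\circ)_\eta.
\end{equation}

By a \emph{domain} we mean a finite union of finite intersections of tubes of open subsets, or of their preimages under algebraic maps, inside some $\mathcal{X}_\eta$. A domain is a compact semi-algebraic subset of $(\mathcal{X}_C)^{\an}$. Contractible spaces are non-empty by convention.

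\begin{lem}\label{lem-top}
(1) Every domain is a Euclidean neighborhood retract (ENR).

\noindent (2) A continuous map between compact ENRs whose fibers are contractible is a homotopy equivalence.

\noindent (3) Let $L$ be a complete valued extension of $C$. If $\mathcal{X}$ is a smooth quasi-projective $L^\circ$-scheme with non-empty connected special fiber, then $\mathcal{X}_\eta$ is contractible.
\end{lem}

\begin{proof}
A domain is locally contractible by \cite[Chapter 14]{HL}. It embeds in a Euclidean space by \cite{HLP}, because $C$ has a countable dense subfield. This gives (1). Part (2) is the theorem on cell-like maps \cite{Lac}. Part (3) is the smooth case of \cite[\S5]{Ber99}, where the skeleton is a point.
\end{proof}

\subsubsection{Posets}
We write $|P|$ for the order complex of a finite poset $P$. By Quillen's fiber lemma \cite[Proposition 1.6]{Qui}, an order-preserving map $f\colon P\to Q$ is a homotopy equivalence if all the sets $f^{-1}(Q_{\le q})$ are contractible, or if all the sets $f^{-1}(Q_{\ge q})$ are. A poset with a least or a greatest element is contractible.

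\begin{lem}\label{lem-nerve}
Let $X$ be a domain and let $a\colon X\to P$ be a map to a finite poset. Suppose that $X_x:=a^{-1}(P_{\ge x})$ is a contractible domain for all $x\in P$. Then $X\simeq|P|$.
\end{lem}

\begin{proof}
Let $T=\bigcup_{x\in P}X_x\times|P_{\le x}|\subset X\times|P|$. The members of this union and all their intersections are compact ENRs, so $T$ is a compact ENR. The fiber of $T\to X$ over $\xi$ is the cone $|P_{\le a(\xi)}|$. The fiber of $T\to|P|$ over an interior point of a simplex with top vertex $x$ is $X_x$. Both projections are therefore homotopy equivalences by Lemma \ref{lem-top}.
\end{proof}

\subsection{Tubes in local models}
\emph{In the rest of this section $G$ is a split reductive group over $\mathcal{O}$ with simply connected derived group, and $\mu$ is a non-central minuscule cocharacter.}

\subsubsection{The local model}
Fix a maximal torus and a Borel subgroup containing it. Let $W_0$ be the Weyl group, $W$ the Iwahori--Weyl group, and $\mathbb{S}$ the set of simple affine reflections. Put
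$$\Adm=\{w\in W : w\le t^\lambda\text{ for some }\lambda\in W_0\mu\}.$$
This poset has a least element $\tau$, of length zero. Its maximal elements $t^\lambda$ have length $d=\langle2\rho,\mu\rangle$. They are its only translations, because $\mu$ is minuscule.

Let $\Fl$ be the affine flag variety of $G$ over $k(\!(u)\!)$, with Schubert cells $\Fl_w^\circ$ and Schubert varieties $\Fl_w$. Let $\mathcal{I}$ be the group scheme over $\mathcal{O}[u]$ obtained from $G$ by dilatation along the Borel subgroup at $u=0$. The local model $M$ lies in the Grassmannian of $\mathcal{I}$-torsors trivialized away from $u=p$. It is the closure of the minuscule Schubert variety $\Gr_\mu$ in the generic fiber. By \cite[\S9]{PZ}, $M$ is flat and projective over $\mathcal{O}$, and $M_k$ is the reduced union of the $\Fl^\circ_w$ for $w\in\Adm$.

For an upper set $U\subset W$ in the Bruhat order, the union $\Fl_U$ of the cells indexed by $U$ is open in $\Fl$. Let $Y(U)\subset M_\eta$ be the tube of $\Fl_U\cap M_k$. It is a domain, and it is non-empty if and only if $U$ meets $\Adm$. We write $Y_w=Y(W_{\ge w})$.

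\subsubsection{Centrality}
For $s\in\mathbb{S}$, the sets
$$U\cup sU=\{v:\max(v,sv)\in U\},\qquad U\cup Us=\{v:\max(v,vs)\in U\}$$
are again upper sets. By the lifting property of the Bruhat order, for $U=W_{\ge v}$ they are $W_{\ge\min(v,sv)}$ and $W_{\ge\min(v,vs)}$.

\begin{prop}\label{prop-central}
For every upper set $U\subset W$ and every $s\in\mathbb{S}$, we have
$$Y(U\cup sU)\simeq Y(U\cup Us).$$
\end{prop}

\begin{proof}
Let $\Gr^{(2)}=LG/L^+\mathcal{I}$ be the Beilinson--Drinfeld Grassmannian over $\mathcal{O}$ in which the loop groups are formed along the divisor $u(u-p)=0$; see \cite[\S10]{PZ}. It is ind-projective. Its special fiber is $\Fl$. Its generic fiber is the product of the affine Grassmannian at $u=p$ and the affine flag variety at $u=0$. The natural map $M\to\Gr^{(2)}$ is the inclusion on special fibers, and it identifies the generic fiber of $M$ with $\Gr_\mu\times\{e\}$.

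The affine root of $s$ defines a homomorphism $\SL_2\to LG$ over $\mathcal{O}$, given by Laurent polynomials in $u$. The $\SL_2$-orbit of the base point is a line $\mathbb{P}^1_{\mathcal{O}}\subset\Gr^{(2)}$. Its special fiber is $\Fl_s$, and its generic fiber is the Schubert variety of $s$ in the second factor. Let $Z\subset\Gr^{(2)}$ be the closure of the subvariety $\Gr_\mu\times\mathbb{P}^1$ of the generic fiber. The line $\mathbb{P}^1_{\mathcal{O}}$ is stable under $L^+\mathcal{I}$, and $Z$ is stable under $\SL_2$. Indeed, by flatness both statements can be checked on generic fibers, and there $u$ is a unit at the point $u=p$. Let $Z(U)\subset Z_\eta$ be the tube of $\Fl_U\cap Z_k$. We compare $Z(U)$ with both sides.

First let $R=M\times^{L^+\mathcal{I}}\mathbb{P}^1$ be the twisted product, which is a $\mathbb{P}^1$-bundle over $M$. Multiplication gives a map $m\colon R\to Z$ which is an isomorphism on generic fibers. Both schemes are projective, so $R_\eta=Z_\eta$. Let $R_U$ be the open subscheme obtained by removing from $R_k$ the points which $m$ sends outside $\Fl_U$. Then $(R_U)_\eta=Z(U)$. Over a point of $\Fl_v^\circ$, the fiber of $R\to M$ is a line whose image under $m$ lies in $\Fl^\circ_v\cup\Fl^\circ_{vs}$ and meets both cells. Its intersection with $R_U$ is thus a connected open subset, which is non-empty exactly when $v\in U\cup Us$. By \eqref{eqn-fiber} and Lemma \ref{lem-top}, the projection is a homotopy equivalence
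$$Z(U)\simeq Y(U\cup Us).$$

Next consider the action map $a\colon\SL_2\times M\to Z$. Let $E\subset\SL_2\times M$ be obtained by removing the points of the special fiber which $a$ sends outside $\Fl_U$. The $\SL_2$-orbit of a point of $\Fl^\circ_v$ lies in $\Fl_v^\circ\cup\Fl_{sv}^\circ$ and meets both cells. So the fiber of $E\to M$ over such a point is open in $\SL_2$, and it is non-empty exactly when $v\in U\cup sU$. As before,
$$E_\eta\simeq Y(U\cup sU).$$
On generic fibers $a(h,x)=(hx,he)$. Hence the fiber of $E_\eta\to Z(U)$ over a point $z$ is
$$(\SL_2\times_{\mathbb{P}^1}\mathscr{H}(z)^\circ)_\eta.$$
Here $\SL_2\to\mathbb{P}^1$ is the orbit map, and the $\mathscr{H}(z)^\circ$-point of $\mathbb{P}^1$ extends the second coordinate of $z$. The scheme in parentheses is a torsor under a Borel subgroup of $\SL_2$, so the fiber is contractible by Lemma \ref{lem-top} (3). Therefore $E_\eta\simeq Z(U)$.
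\end{proof}

\subsubsection{Contractibility}
Let $x\in W$ and $s\in\mathbb{S}$ satisfy $\ell(sxs)=\ell(x)+2$. We then call $(x,sx)$ and $(x,xs)$ \emph{elementary pairs}.

\begin{lem}\label{lem-moves}
Every $w\in W$ is joined to a translation by a chain of elementary pairs.
\end{lem}

\begin{proof}
Suppose first that $\ell(sws)=\ell(w)$ and $sws\ne w$. By the exchange condition, one of $sw$, $ws$ is shorter than $w$ and the other is longer. If $x$ is the shorter one, then $sxs$ is the longer one, and $\{sx,xs\}=\{w,sws\}$. So $w$ and $sws$ are joined.

By a theorem of Rostami \cite{Ros}, an element $w$ which is not a translation can be carried by length-preserving conjugations by simple reflections to an element $x$ with $\ell(sxs)=\ell(x)+2$ for some $s$. Thus $w$ is joined to a longer element.

It remains to bound the lengths of the elements joined to $w$. For a cocharacter $\nu$ let $\Adm(\nu)$ be defined as above. If $st^\lambda>t^\lambda$, then $st^\lambda=t^{\lambda'}s$ with $\lambda'\in W_0\lambda$, and symmetrically. Hence $\Adm(\nu)\cup s\Adm(\nu)=\Adm(\nu)\cup\Adm(\nu)s$. In other words, $\min(v,sv)$ lies in $\Adm(\nu)$ if and only if $\min(v,vs)$ does. Taking $v=sx$ and $v=xs$, we see that $\Adm(\nu)$ contains both members of an elementary pair or neither. Now $w$ lies in some $\Adm(\nu)$, which is a finite set, and a longest element joined to $w$ is a translation.
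\end{proof}

\begin{theorem}\label{thm-tubes}
The domain $Y_w$ is contractible for every $w\in\Adm$. Moreover, $Y(U)\simeq|U\cap\Adm|$ for every upper set $U\subset W$.
\end{theorem}

\begin{proof}
Let $(x,v)$ be an elementary pair. Then $\{\min(v,sv),\min(v,vs)\}=\{x,v\}$, so Proposition \ref{prop-central} for $U=W_{\ge v}$ gives $Y_x\simeq Y_v$. By Lemma \ref{lem-moves} we may assume that $w$ is a translation in $\Adm$, and hence a maximal element. Then $\Fl^\circ_w$ is an affine space which is open in the reduced scheme $M_k$. So $M$ is smooth along it, and Lemma \ref{lem-top} (3) applies. The second statement follows from Lemma \ref{lem-nerve}.
\end{proof}

\subsubsection{Duality for the admissible set}
We use the convention that $S^{-1}$ is the empty set, with $\widetilde H_{-1}(S^{-1})=\Z$.

\begin{cor}\label{cor-duality}
If $\Adm\smallsetminus\{\tau\}=A\sqcup A'$, then $\widetilde H_i(|A|,\Z)\cong\widetilde H^{d-2-i}(|A'|,\Z)$ for all $i$.
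\end{cor}

\begin{proof}
For $w\in\Adm$ let $L_w=\Adm_{>w}$. We claim that $|L_w|$ has the homology of $S^{d-\ell(w)-1}$. This is clear for maximal $w$. Let $(x,v)$ be an elementary pair in $\Adm$, say with $v=sx$. For $U=W_{>v}$ we have
$$U\cup sU=W_{>x}\smallsetminus\{v\},\qquad U\cup Us=W_{\ge v}.$$
So $|L_x\smallsetminus\{v\}|$ is contractible by Proposition \ref{prop-central} and Theorem \ref{thm-tubes}. The complex $|L_x|$ is the union of this subcomplex and the cone $|\Adm_{\ge v}|$, and they meet in $|L_v|$. Thus $|L_x|\simeq\Sigma|L_v|$. The case $v=xs$ is symmetric, and the claim follows from Lemma \ref{lem-moves}.

Open Bruhat intervals are spheres \cite{BW}. The link of a simplex of $|L_\tau|$ is a join of such intervals and of some $|L_w|$, so it has the homology of a sphere of the expected dimension. Therefore $|L_\tau|$ is a homology manifold with the homology of $S^{d-1}$. The complement of $|A'|$ in it deformation retracts onto $|A|$, and we conclude by Alexander duality \cite[\S\S70--71]{Mun}.
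\end{proof}

\subsection{Schemes with a local model diagram}\label{sect-diagram}
Let $\mathbf{f}\subset\mathbb{S}$ generate a finite subgroup $W_{\mathbf{f}}$. Let $\mathcal{G}$ be the corresponding parahoric $\mathcal{O}$-group scheme and $M_{\mathbf{f}}$ its local model \cite{PZ}. The map $M\to M_{\mathbf{f}}$ is an isomorphism on generic fibers, so $M_{\mathbf{f},\eta}=M_\eta$. On special fibers it sends $\Fl^\circ_w$ into a $\mathcal{G}_k$-orbit $O_w$, which depends only on $W_{\mathbf{f}}wW_{\mathbf{f}}$. The closure of $O_w$ is normal \cite[\S9]{PZ}, and the stabilizers of its geometric points are connected (cf.~\cite[\S2.1]{CX}).

A \emph{local model diagram} for a quasi-projective $\mathcal{O}$-scheme $\mathcal{X}$ is a diagram
$$\mathcal{X}\longleftarrow\widetilde{\mathcal{X}}\xrightarrow{\ q\ }M_{\mathbf{f}}$$
in which the left map is a $\mathcal{G}$-torsor and $q$ is smooth and $\mathcal{G}$-equivariant. For $w\in\Adm$, the scheme $q^{-1}(O_w)$ descends to the \emph{Kottwitz--Rapoport stratum} $\mathcal{X}_w\subset\mathcal{X}_k$. Since $q$ is smooth, the closure of $\mathcal{X}_w$ is normal, and it contains $\mathcal{X}_v$ for $v\le w$. So each connected component of $\mathcal{X}_v$ lies in the closure of exactly one connected component of $\mathcal{X}_w$. We define
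$$P(\mathcal{X})=\{(w,Z):w\in\Adm,\ Z\in\pi_0(\mathcal{X}_w)\},$$
with $(v,Z)\le(w,Z')$ if $v\le w$ and $Z\subset\overline{Z'}$. Note that we index by $\Adm$ even when $\mathbf{f}\ne\emptyset$.

\begin{theorem}\label{thm-dual}
There is a homotopy equivalence $\mathcal{X}_\eta\simeq|P(\mathcal{X})|$, compatible with the maps from both sides to $\pi_0(\mathcal{X}_k)$.
\end{theorem}

\begin{proof}
The group scheme $\mathcal{G}$ is smooth with connected fibers. By \eqref{eqn-fiber} and Lemma \ref{lem-top}, it follows that $\widetilde{\mathcal{X}}_\eta\simeq\mathcal{X}_\eta$.

Let $x\in\widetilde{\mathcal{X}}_\eta$. View $q(x)$ as a point of $M_\eta$, and let $\Fl^\circ_{w(x)}$ be the cell containing its reduction. The image of $x$ in $\mathcal{X}_\eta$ then reduces into a component $Z(x)$ of $\mathcal{X}_{w(x)}$. This defines a map $a\colon\widetilde{\mathcal{X}}_\eta\to P(\mathcal{X})$. By Lemma \ref{lem-nerve}, it suffices to show that $T=\{x:a(x)\ge(w,Z)\}$ is a contractible domain for each $(w,Z)$.

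Let $V\subset\mathcal{X}_k$ be the union of those components of strata whose closure contains $Z$. The closure of a component is a union of components, so $V$ is open. For $w'\ge w$ the intersection $V\cap\mathcal{X}_{w'}$ is a single component $Z'$. Let $\widetilde V\subset\widetilde{\mathcal{X}}_k$ be the preimage of $V$. Then $T$ is the intersection of $q^{-1}(Y_w)$ with the tube of $\widetilde V$, so it is a domain.

Let $y\in Y_w$ reduce into $\Fl^\circ_{w'}$, and let $\bar y\in O_{w'}$ be its reduction in $M_{\mathbf{f}}$. The fiber of $T\to Y_w$ over $y$ is the generic fiber of a smooth $\mathscr{H}(y)^\circ$-scheme with special fiber $q^{-1}(\bar y)\cap\widetilde V$. Over an algebraically closed field, this special fiber is a torsor over $Z'$ under the stabilizer of $\bar y$. It is therefore non-empty and connected. By Lemma \ref{lem-top} we get $T\simeq Y_w$, which is contractible by Theorem \ref{thm-tubes}. All the maps used lie over $\pi_0(\mathcal{X}_k)$.
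\end{proof}

\section{Applications to Shimura varieties}
\emph{We return to the setting of the introduction, and we apply the previous section to the split group $G_{\breve\Q_p}$.}

\subsection{Basic elements of the admissible set}
\subsubsection{Supports}
The Frobenius $\sigma$ acts on $W$ and preserves $\mathbb{S}$. Put $\delta=\operatorname{Ad}(\tau)\circ\sigma$. Number the $\Q_p$-simple factors of $G^{\ad}$ on which $\mu$ is non-trivial by $j=1,\dots,m$. Let $\Delta_j$ be the set of $\delta$-orbits of simple reflections in the $j$th factor, and let $\Delta=\bigsqcup_j\Delta_j$. Then $r=\sum_j(|\Delta_j|-1)$.

A subset $D\subset\Delta$ is \emph{proper} if it contains no $\Delta_j$. This means that the reflections in $D$ generate a finite group $W_D$. The proper subsets, under reverse inclusion, form the face poset of a chamber of $\mathscr{B}$.

For $w\in\Adm$, let $\supp(w)\subset\Delta$ be the set of orbits which meet a reduced word for $w\tau^{-1}$. We call $w$ \emph{basic} if $\supp(w)$ is proper. This gives a partition $\Adm=\Adm^{\bas}\sqcup\Adm^{\nb}$ into a lower set and an upper set.

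\begin{lem}\label{lem-max}
(1) If $s\in\mathbb{S}$ lies in an irreducible component on which $\mu$ is non-central, then $s\tau\in\Adm$.

\noindent (2) For proper $D$, the set $\Adm\cap W_D\tau$ has a greatest element $m_D$, and $\supp(m_D)=D$.

\noindent (3) The complex $|\Adm^{\nb}|$ has the integral homology of $S^{d-r-1}$.
\end{lem}

\begin{proof}
If $s\tau\notin\Adm$, then $t^{\lambda-\lambda'}$ lies in the group generated by $\mathbb{S}\smallsetminus\{s\}$ for all $\lambda,\lambda'\in W_0\mu$. This group has finite image in the affine Weyl group of the component of $s$. So $\mu$ is central on that component, which proves (1).

He and Yu \cite{HY} prove that the fibers of the level-changing maps between geometric special fibers of local models are single Schubert varieties. For the fiber through $\tau$, this says that $m_D$ exists. Every orbit in $\Delta_j$ meets every irreducible component of the $j$th factor, so $\supp(m_D)=D$ by (1).

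By (2) and the fiber lemma, $\supp$ is a homotopy equivalence from $\Adm^{\bas}\smallsetminus\{\tau\}$ to the poset of non-empty proper subsets. The latter is the boundary $S^{r-1}$ of a chamber. Now (3) follows from Corollary \ref{cor-duality}.
\end{proof}

\subsubsection{A suspension formula}
Let $\Phi$ be a functor from the subsets of $\Delta$, ordered by inclusion, to non-empty finite sets. Assume that $\Phi(D)$ is a point when $D$ is not proper. Define
\begin{align*}
P_\Phi&=\{(w,z):w\in\Adm,\ z\in\Phi(\supp(w))\},\\
B_\Phi&=\{(D,z):D\text{ proper},\ z\in\Phi(D)\}.
\end{align*}
In both posets $(x,z)\le(x',z')$ means that $x\le x'$ and that $z$ maps to $z'$.

\begin{prop}\label{prop-susp}
(1) We have $|P_\Phi|\simeq\Sigma^{d-r}|B_\Phi|$.

\noindent (2) Suppose there is $o\in\Delta$ such that $\Phi(D)\to\Phi(D\cup\{o\})$ is bijective for all $D$. Then $|P_\Phi|$ is contractible.
\end{prop}

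\begin{proof}
The poset $\Adm$ is a product $\prod_jA_j$ indexed by the factors. Write $A_j=A_j^{\bas}\sqcup A_j^{\nb}$, where $A_j^{\nb}$ consists of the elements with support $\Delta_j$. Adjoin a least element $0$ to each $A_j^{\nb}$, and let
$$Q=\prod_j\bigl(A_j^{\nb}\cup\{0\}\bigr)\smallsetminus\{(0,\dots,0)\}.$$
Let $c\colon\Adm^{\nb}\to Q$ replace every basic coordinate by $0$. Each $c^{-1}(Q_{\ge y})$ has a least element, so $c$ is a homotopy equivalence. By Lemma \ref{lem-max} (3), $|Q|$ has the homology of $S^{d-r-1}$.

Order $B_\Phi\sqcup Q$ by placing all of $B_\Phi$ below all of $Q$. Its order complex is the join of $|B_\Phi|$ and $|Q|$. Define an order-preserving map
$$f\colon P_\Phi\to B_\Phi\sqcup Q,\qquad f(w,z)=\begin{cases}(\supp(w),z),&w\text{ basic},\\ c(w),&\text{otherwise.}\end{cases}$$
We check the hypothesis of the fiber lemma. The preimage of the elements below $(D,z)$ has the greatest element $(m_D,z)$.

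Now let $y=(y_j)\in Q$. The preimage of the elements below $y$ is the part of $P_\Phi$ lying over $\prod_jE_j$, where $E_j=A_j^{\bas}\cup(A_j)_{\le y_j}$, and $E_j=A_j^{\bas}$ if $y_j=0$. Choose $j$ with $y_j\ne0$ and put $E=\prod_{i\ne j}E_i$. The preimage is the union of the lower sets $P'$ and $P''$ lying over $(A_j)_{\le y_j}\times E$ and $A_j^{\bas}\times E$, respectively.

There is a single element of $P_\Phi$ over each $(y_j,e)$. So $P'\to E$ is a homotopy equivalence by the fiber lemma, and $P'$ is contractible because $E$ has a least element. Next, taking the support in the $j$th coordinate maps both $P''$ and $P'\cap P''$ to the poset
$$\{(D,e,z):D\subsetneq\Delta_j,\ e\in E,\ z\in\Phi(D\cup\supp(e))\}.$$
For both maps, the preimage of the elements below $(D,e,z)$ has a greatest element. For $P''$ this is Lemma \ref{lem-max} (2). For $P'\cap P''$, its $j$th coordinate is given by the Demazure product of those letters in a reduced word for $y_j$ which belong to $D$. This element has support $D$ because $y_j$ has support $\Delta_j$. Hence $P'\cap P''\to P''$ is a homotopy equivalence, and $P'\cup P''\simeq P'$ is contractible.

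Thus $|P_\Phi|$ is homotopy equivalent to the join of $|B_\Phi|$ and $|Q|$. If $d=r$, then $Q$ is empty and (1) follows. If $d>r$, the join is homotopy equivalent to $|B_\Phi|\wedge\Sigma|Q|$, and we claim that $\Sigma|Q|\simeq S^{d-r}$. For $d-r\ge2$ this suspension is a simply connected complex with the homology of a sphere. For $d-r=1$ it is the wedge of a circle with the suspensions of the two acyclic components of $|Q|$, and these suspensions are contractible. This proves (1).

For (2), let $o\in\Delta_j$. The map $(D,z)\mapsto(D\smallsetminus\{o\},z)$ is a deformation retraction of $B_\Phi$ onto the subposet where $o\notin D$. On this subposet we may enlarge $D$ to $D\cup(\Delta_j\smallsetminus\{o\})$, which is still proper. This is a deformation retraction onto the subposet where $D\cap\Delta_j=\Delta_j\smallsetminus\{o\}$. There $\Phi(D)=\Phi(D\cup\{o\})$ is a point, so this last subposet has a least element. Hence $|B_\Phi|$ is contractible, and we apply (1).
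\end{proof}

\subsection{Kottwitz--Rapoport strata}
\subsubsection{The complex $B$}\label{sect-B}
Let $b\in G(\breve\Q_p)$ be a lift of $\tau$. It is basic, and $J(\Q_p)$ is the group of fixed points of $\operatorname{Ad}(b)\circ\sigma$. For proper $D$, let $\breve P_D\subset G(\breve\Q_p)$ be the standard parahoric of type $D$, and let $P_D=\breve P_D\cap J(\Q_p)$. Put
$$\Pi=H(\Q)\backslash H(\A_f)/H^{\der}(\A_f)P_\emptyset K^p.$$
This set is unchanged if $P_\emptyset$ is replaced by $P_D$. Fix $\xi\in\Pi$. For proper $D$, let $\Phi(D)$ be the fiber over $\xi$ of
$$H(\Q)\backslash H(\A_f)/P_DK^p\longrightarrow\Pi,$$
and let $\Phi(D)$ be a point otherwise. We define $B=|B_\Phi|$. It is the barycentric subdivision of the polysimplicial complex whose faces of type $D$ are the elements of $\Phi(D)$. If $r>0$, strong approximation identifies it with a quotient of $\mathscr{B}$.

\subsubsection{Integral models}\label{sect-models}
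The group $K_p$ corresponds to a $\sigma$-stable subset $\mathbf{f}\subset\mathbb{S}$, contained in the factors $1,\dots,m$. Let $[\mathbf{f}]\subset\Delta$ be the set of orbits which meet it, and let $\breve K\subset G(\breve\Q_p)$ be the parahoric of type $\mathbf{f}$. For $w\in\Adm$ put
$$D(w)=\supp(w)\cup[\mathbf{f}],\qquad X_w(b)=\{g\breve K:g^{-1}b\sigma(g)\in\breve Kw\breve K\},$$
and let $X(\mu,b)$ be the union of the $X_w(b)$. Let $\mathcal{S}$ and $\mathcal{S}^0$ be quasi-projective $\mathcal{O}$-models of the Shimura variety at level $K$ and at Iwahori level. We assume the following properties, the first two for both models.

\begin{enumerate}
\item[(S1)] The model has a local model diagram as in \S\ref{sect-diagram}.
\item[(S2)] The perfection of the basic locus is $H(\Q)\backslash X(\mu,b)\times G(\A_f^p)/K^p$. If $D(w)$ is proper, the stratum $\mathcal{S}_w$ lies in the basic locus and corresponds to $X_w(b)$. There is a bijection $\pi_0(\mathcal{S}_k)\cong\Pi$ under which the point given by $g\in H(\A_f)$ lies on the component given by $g$.
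\item[(S3)] There is a surjection $\mathcal{S}^0_k\to\mathcal{S}_k$ which sends $\mathcal{S}^0_w$ into $\mathcal{S}_w$ and is compatible with (S2).
\item[(S4)] For $w\in\Adm^{\nb}$, the map $\pi_0(\mathcal{S}^0_w)\to\pi_0(\mathcal{S}^0_k)$ is bijective.
\end{enumerate}

Suppose that the datum is of Hodge type, that $p>2$, and that $G_{\Q_p}$ is unramified. Then the models of Kisin--Pappas have these properties. Property (S1) is proved in \cite{KP, KPZ}. The maps in (S3) are constructed in \cite{Zhou}. Properties (S2) and (S4) are proved in \cite[\S\S3--4]{vH}.

\subsubsection{Connected components}
Let $\mathcal{S}^\xi_w$ be the part of $\mathcal{S}_w$ lying in the component $\xi$. The first part of the next lemma is standard, cf.~\cite{GH}.

\begin{lem}\label{lem-strata}
(1) If $D(w)$ is proper, then $\pi_0(\mathcal{S}_w^\xi)=\Phi(D(w))$, compatibly with the closure relations.

\noindent (2) If $D(w)$ is not proper, then $\mathcal{S}^\xi_w$ is non-empty and connected.
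\end{lem}

\begin{proof}
Let $D=D(w)$ be proper. Then $\breve Kw\breve K\subset\breve P_Db$, so Lang's theorem gives
$$X_w(b)=J(\Q_p)\times^{P_D}\bigl(X_w(b)\cap\breve P_D/\breve K\bigr).$$
The second factor is the perfection of a parabolic Deligne--Lusztig variety for the reductive quotient of $\breve P_D$, with Frobenius $\operatorname{Ad}(b)\circ\sigma$. No proper $\delta$-stable standard parabolic subgroup of $W_D$ contains $W_{\mathbf{f}}w\tau^{-1}$. By the criterion of Bonnaf\'e--Rouquier \cite{BR}, this variety is irreducible. Hence $\pi_0(X_w(b))=J(\Q_p)/P_D$, and the closure relations are given by the natural projections. Now (1) follows from (S2).

For (2), suppose that $\Delta_j\subset D(w)$. The closure of $\mathcal{S}_w^\xi$ is normal, so it suffices to show that this closure is non-empty and connected. Let $N$ be the lower set of those $v\in\Adm$ with $O_v\subset\overline{O_w}$. Let $T$ be the union of the Iwahori strata $\mathcal{S}^{0,\xi}_v$ for $v\in N$. By (S3), $T$ maps onto the closure of $\mathcal{S}_w^\xi$.

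Every connected component of $T$ meets the non-empty finite set $\mathcal{S}^{0,\xi}_\tau=\Phi(\emptyset)$. This follows from (1) at Iwahori level for basic $v$, and from (S4) for the other $v$. So we must connect the points of $\Phi(\emptyset)$ inside $T$.

For each $o\in\Delta_j$, the set $N$ contains an element with support $\{o\}$. This is clear if $o\in\supp(w)$. Otherwise choose $s\in o\cap\mathbf{f}$. If $\mu$ is non-central on the irreducible component of $s$, take $s\tau$. If not, let $n\ge1$ be minimal such that $\mu$ is non-central on the component of $\sigma^n(s)$. Since $\tau$ acts trivially on the components where $\mu$ is central, we have $\delta^n(s)\tau=\tau\sigma^n(s)$, and we take this element. In both cases the chosen element lies in $W_{\mathbf{f}}\tau W_{\mathbf{f}}$, and it lies in $\Adm$ by Lemma \ref{lem-max} (1).

If $|\Delta_j|=1$, then $N$ contains a non-basic element $v$. By (S4), the closure of $\mathcal{S}_v^{0,\xi}$ is connected and contains $\Phi(\emptyset)$, so we are done. If $|\Delta_j|>1$, consider the function which sends $g\in H(\A_f)$ lying over $\xi$ to the component of $T$ containing the corresponding point. By (1) it is right invariant under $K^p$ and under $P_{\{o\}}$ for all $o\in\Delta_j$. The groups $P_{\{o\}}$ generate a group containing the $j$th factor of $J^{\der}(\Q_p)$, which is non-compact and normal in $H(\A_f)$. The function is also left invariant under $H(\Q)$. By strong approximation it is invariant under $H^{\der}(\A_f)$, and hence constant.
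\end{proof}

\subsection{The homotopy type}

\begin{theorem}\label{thm-main}
Assume \textup{(S1)--(S4)}. Let $X\subset\mathcal{S}_\eta$ be the tube of the component $\xi$ of $\mathcal{S}_k$.
\begin{enumerate}
\item If $\mathbf{f}=\emptyset$, then $X\simeq\Sigma^{d-r}B$.
\item If $\mathbf{f}\ne\emptyset$, then $X$ is contractible.
\end{enumerate}
These tubes are the connected components of $\mathcal{S}_\eta$.
\end{theorem}

\begin{proof}
Let $\Psi(D)=\Phi(D\cup[\mathbf{f}])$. By Lemma \ref{lem-strata}, the part of $P(\mathcal{S})$ lying over $\xi$ is $P_\Psi$. So $X\simeq|P_\Psi|$ by Theorem \ref{thm-dual}. If $\mathbf{f}=\emptyset$, then $\Psi=\Phi$ and we apply Proposition \ref{prop-susp} (1). Otherwise any $o\in[\mathbf{f}]$ satisfies the hypothesis of Proposition \ref{prop-susp} (2). Finally, $\Sigma^{d-r}B$ is connected: either $d>r$, or $r=d>0$ and $B$ is a quotient of $\mathscr{B}$.
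\end{proof}

We call a function $f\colon\Phi(\emptyset)\to\Lambda$ a \emph{Steinberg form} if
$$\sum_{x\in P_{\{o\}}/P_\emptyset}f(gx)=0$$
for all $g$ and all $o\in\Delta$ such that $\{o\}$ is proper. Equivalently, the corresponding generators of the Iwahori--Hecke algebra of $J$ act on $f$ by $-1$.

\begin{cor}\label{cor-JL}
Let $\mathbf{f}=\emptyset$ and let $\Lambda$ be an abelian group. Then $\widetilde H_i(X,\Lambda)\cong\widetilde H_{i-d+r}(B,\Lambda)$ for all $i$. If $r>0$, then $H_d(X,\Lambda)$ is isomorphic to the group of Steinberg forms $\Phi(\emptyset)\to\Lambda$.
\end{cor}

\begin{proof}
The first statement is the suspension isomorphism. For the second, compute $H_r(B,\Lambda)$ with the polysimplicial cells, oriented through their projection to the standard chamber. A top-dimensional chain is a function on $\Phi(\emptyset)$. It is a cycle exactly when it sums to zero on the fibers of $\Phi(\emptyset)\to\Phi(\{o\})$ for every proper $\{o\}$. Since $K$ is neat and $H^{\ad}(\mathbb{R})$ is compact, the stabilizers in $H(\Q)$ are central, so these fibers are copies of $P_{\{o\}}/P_\emptyset$.
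\end{proof}

\end{document}
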